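\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\MM}{\mathcal M}
\newcommand{\FF}{\mathcal F}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak n}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{The sign of two-dimensional geometric Galois representations}
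\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{The sign in dimension two}

Let $p$ be a prime, $\rho:G_\Q\to\GL_2(\Qpb)$ a continuous representation, and $c\in G_\Q$ a complex conjugation. One calls $\rho$ \emph{odd} if $\det\rho(c)=-1$, and \emph{even} otherwise. In the even case $\rho(c)$ is a scalar.

This is the first instance of the sign studied by Bella\"iche and Chenevier in \cite{BC}. Let $K$ be an imaginary quadratic field over which $\rho$ is irreducible, and $\langle\ ,\ \rangle$ the determinant form on $\Qpb^2$. The pairing $(x,y)\mapsto\langle x,\rho(c)y\rangle$ identifies $\rho|G_K$ with a twist of the dual of its conjugate. It is symmetric if $\rho$ is odd and alternating if $\rho$ is even. So $\rho$ is odd exactly when $\rho|G_K$ has sign $+1$.

The theorem of \cite{BC} is that the sign is $+1$ for representations attached to regular algebraic polarized automorphic forms. One expects that $p$-adic Hodge theory alone forces this sign, with no automorphic form given in advance.

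\subsection{The context: the conjecture of Fontaine and Mazur}

A representation is \emph{geometric} if it is unramified almost everywhere and de Rham at $p$. The following is the regular case of the conjecture made in \cite{FM} for $\GL_2$ over $\Q$.

\begin{conj}\label{FMconj}
An irreducible geometric representation $\rho:G_\Q\to\GL_2(\Qpb)$ with distinct Hodge--Tate weights is a twist of the representation attached to a cuspidal eigenform of weight at least $2$.
\end{conj}

The statement has no parity hypothesis, so it has two halves: the odd $\rho$ are modular, and the even $\rho$ do not exist. The first half is now known. For $p>2$ it results from the work of many people, including Skinner--Wiles, Khare--Wintenberger, Kisin and Emerton, and was completed in \cite{Pan,Tu1,Zh}. For $p=2$ it is proved in the recent preprint \cite{OAI}, after \cite{Tu2,Th2}.

\subsection{The result}

We prove the second half.

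\begin{theorem}\label{main}
Let $p$ be any prime. Every irreducible geometric representation $\rho:G_\Q\to\GL_2(\Qpb)$ with distinct Hodge--Tate weights is odd.
\end{theorem}

Nothing is assumed about the residual representation, which may be trivial. Together with the results just quoted, Theorem~\ref{main} gives:

\begin{cor}
Conjecture~\ref{FMconj} is true.
\end{cor}

We say nothing about representations with equal Hodge--Tate weights.

The main step is a lifting theorem, valid in any dimension and for any $p$. The notations are explained in \S\ref{notations}, and the relation $\sim$, which means that two local representations lie in one irreducible family, in \S\ref{connected}.

\begin{theorem}\label{lifting}
Let $F$ be totally real, $K/F$ a CM extension, and $r_0,r_1:G_F\to\GG_n(\OO)$ two polarized representations, unramified almost everywhere, with the same reduction modulo $\varpi$. Put $H=G_{K(\zeta_{p^\infty})}$. Assume that:
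\begin{itemize}
\item[(i)] $\rho_0|H$ and $\rho_1|H$ are absolutely irreducible, and the elements with $n$ distinct eigenvalues are dense in $\rho_1(H)$;
\item[(ii)] $\rho_0|G_w\sim\rho_1|G_w$ for every finite place $w$ of $K$;
\item[(iii)] $\rho_1$ belongs to a weakly compatible system which is regular, irreducible, polarized and totally odd.
\end{itemize}
Then $\rho_0|G_{KF'}$ is automorphic for some totally real extension $F'/F$.
\end{theorem}

\subsection{Historical remarks}

The previous results on even representations are due to Calegari, first for ordinary $\rho$ \cite{Ca1} and then in general \cite{Ca2}. He proved Theorem~\ref{main} when $p>7$, $\bar\rho$ is irreducible and not dihedral, and $\bar\rho|G_{\Q_p}$ is not a twist of an extension of $1$ by the cyclotomic character. We follow his plan: tensor the adjoint of $\rho$ with the adjoint of a modular form, prove that the product is potentially automorphic, and compute the trace of $c$. The exchange of tensor factors in \S\ref{end} is his variant of a trick of Harris. His residual hypotheses are largely those of the lifting theorems he uses, and Theorem~\ref{lifting} is what removes them.

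Newton and Thorne \cite{NT,Th1} showed how to use Taylor--Wiles primes with a big image hypothesis in characteristic $0$ only. We use their theorem on adjoint Selmer groups, and Lemma~\ref{detect} is a form of their comparison of cocycles with traces. Recently Thorne \cite{Th2} proved the potential modularity of odd, ordinary, potentially crystalline representations of weights $\{0,1\}$, without residual hypothesis. He uses Hensel's lemma with a constant that does not grow with the base field, and we take this idea from him. His method approximates $\rho$ closely by abelian varieties with real multiplication, which is impossible for an even $\rho$. The construction of lifts by allowing ramification at auxiliary primes goes back to Ramakrishna; see \cite{FKP} for the version with bounded error terms.

\subsection{Idea of the proof}

If $\rho$ is even, its adjoint becomes trivial modulo $p$ over a totally real field. Over a CM field it is then congruent, as a polarized representation, to the adjoint of an odd representation with reducible reduction. The different behaviour of $c$ is invisible there. So we need a lifting theorem that tolerates a trivial residual representation. As in \cite{BC}, we move a property from one representation to another along a $p$-adic family. Two constructions produce the family.

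On the Galois side, we join $r_0$ to $r_1$. Moret-Bailly's theorem gives such a path modulo $\varpi^N$, over some totally real field. If $N$ is large in terms of the images of $r_0$ and $r_1$, Newton's method improves it to any precision. The price is ramification at auxiliary primes, where a generator $\Sigma$ of inertia and a Frobenius element $\Phi$ satisfy
\begin{equation}\label{chart}
\rho(\Sigma)=1+2y\,\rho(\Phi).
\end{equation}

On the automorphic side, the residual Frobenius elements may be trivial, and then the usual modules of Taylor--Wiles level have no bounded rank. But equation \eqref{chart} is symmetric in the eigenvalues. We may therefore impose it on automorphic forms and take coinvariants under the Weyl group. This gives a \emph{finite free} module over $\OO[[y]]$ which deforms the forms of the initial level.

The two families agree near $r_1$ because the adjoint Selmer group of $r_1$ vanishes. Hence the whole path is automorphic, and so is its end $r_0$.

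\subsection{Notations and conventions}\label{notations}

We write $\eps$ for the cyclotomic character and $\omega$ for its reduction. The coefficient field $E/\Q_p$ has integers $\OO$ and uniformizer $\varpi$; it is enlarged when needed. The letter $F$ denotes a totally real field, $K$ a CM quadratic extension, and $\eta$ the quadratic character of $K/F$. When $F$ is replaced by $F'$, the field $K$ is replaced by $KF'$.

As in \cite[\S2.1]{CHT}, let $\GG_n=(\GL_n\times\GL_1)\rtimes\{1,\jmath\}$, with $\jmath(g,a)\jmath^{-1}=(a\,{}^tg^{-1},a)$, and let $\nu(g,a)=a$, $\nu(\jmath)=-1$. A \emph{polarized representation} over an $\OO$-algebra $A$ is a continuous morphism $r:G_F\to\GG_n(A)$ such that $G_K$ is the inverse image of the neutral component and $\nu\circ r=\eps^{1-n}\eta^n$. We denote by $\rho$, with the same decorations as $r$, the resulting representation $G_K\to\GL_n(A)$, and by $\ad r$ the adjoint action on $M_n(A)$. The involutions outside the neutral component with $\nu=-1$ are the $(P,1)\jmath$ with $P$ symmetric. Thus the sign $+1$ is part of the definition, and \emph{the image of a complex conjugation always lifts, as an involution, along a surjection of local rings.} We call $\rho$ \emph{automorphic} if it is attached to a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_n$ over $K$.

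Let $L/\Q_p$ be finite and $I$ a bounded interval. A finite $\Z_p[G_L]$-module is \emph{$I$-semistable} if it is a subquotient of a lattice in a semistable representation with weights in $I$. This property passes to sums and subquotients. By Liu's theorem \cite{Li}, a lattice all of whose finite quotients are $I$-semistable spans a semistable representation.

We use the following three theorems. The terminology for compatible systems is that of \cite[\S5.1]{BLGGT}.
\begin{itemize}
\item[(A)] A weakly compatible system over a CM or totally real field which is regular, irreducible, polarized and totally odd becomes automorphic over a finite extension of the same kind. This extension can be taken linearly disjoint from any given finite extension \cite[Thm.~5.4.1]{BLGGT}.
\item[(B)] If $r$ is polarized, $\rho$ is automorphic and $\rho|H$ is absolutely irreducible, then $H^1_f(F,\ad r\otimes E)=0$ \cite{NT,Th1}. The local components of $\rho$ are pure \cite{Car}, so this group contains every class which is unramified almost everywhere and lies in $H^1_g$ at the places above $p$.
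\item[(C)] Let $n$ be odd and $\tau:G_F\to\mathrm O_n(\Qpb)$. If $(\tau\otimes\eps^{(1-n)/2})|G_K$ is irreducible and automorphic, then $\tr\tau(c)=\pm1$ for every complex conjugation $c$. This is Taylor's theorem \cite[Prop.~A]{Ta2}, after descent to $F$ \cite[Lemma~2.2.2]{BLGGT}.
\end{itemize}

\section{Sorites on families of representations}

\subsection{The notion of connected representations}\label{connected}

Let $L/\Q_\ell$ be finite. Two continuous representations $\rho_0,\rho_1:G_L\to\GL_n(\Qpb)$ are \emph{connected}, written $\rho_0\sim\rho_1$, if the following holds. There are a finite extension $L'/L$, a reduced and geometrically irreducible affinoid $Y$, and a continuous representation $G_{L'}\to\GL_n(\OO(Y))$ having two fibres isomorphic to $\rho_0|G_{L'}$ and $\rho_1|G_{L'}$. If $\ell=p$, we also ask that all the fibres be semistable, with the same Hodge--Tate weights.

This is a variant of the relation of \cite[\S\S1.3--1.4]{BLGGT} that ignores lattices. It is preserved by restriction, by tensor products, and by the adjoint representation $\Ad:\GL_2\to\SO_3$. We never use transitivity.

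Let $R$ be a complete noetherian local normal domain, flat over $\OO$ and with an $\OO$-point. The rigid generic fibre $X$ of $\mathrm{Spf}\,R$ is normal and geometrically connected \cite[\S7]{dJ}, and so is a finite product of such spaces. If $f_1,\dots,f_b$ generate the maximal ideal, $X$ is the increasing union of the affinoids $X(j)$ defined by $|f_i|\le|\varpi|^{1/j}$. Hence:
\begin{equation}\label{exhaust}
\text{two points of $X$ lie in one connected component of $X(j)$ for $j\gg0$.}
\end{equation}

When $\ell=p$, call a two-dimensional representation \emph{ordinary of weight $k$} if, on an open subgroup and up to twist, it is an extension of $1$ by the product of $\eps^k$ and an unramified character.

\begin{lemma}\label{examples}
Let $n=2$. We have $\Ad\rho_0\sim\Ad\rho_1$ in each of the following cases.
\begin{itemize}
\item[(a)] $\ell=p$, and $\rho_0,\rho_1$ lie on the same geometric irreducible component of a potentially semistable deformation ring.
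\item[(b)] $\ell=p$, and both are ordinary of the same weight $k\geq2$.
\item[(c)] $\ell\ne p$, and their monodromy operators are both zero or both non-zero.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), apply \eqref{exhaust} to the normalization of the component.

For (b), we may assume that both are extensions of $1$ by $\eps^k\mathrm{unr}(\alpha)$, with $\alpha$ in the disc $|\alpha-1|\le|p|$. As $k\ge2$, the groups $H^0$ and $H^2$ of these characters vanish. So their $H^1$ form a vector bundle on the disc, and all the extensions are crystalline. Take for $Y$ a large ball in this bundle.

For (c), if the monodromy is non-zero, both are twists of the non-split extension of $1$ by $\eps$. If it is zero, both become unramified with Frobenius in the affinoid group $\{g\equiv1\bmod p\}$, which we take for $Y$.
\end{proof}

\subsection{A common base}

\begin{lemma}\label{base}
Let $\rho_{0,v}\sim\rho_{1,v}:G_{L_v}\to\GL_n(\OO)$ be finitely many connected pairs, and let $\pi\neq0$ lie in the maximal ideal of $\OO$. After enlarging $\OO$ and the $L_v$, there exist a complete noetherian local domain $A$, flat over $\OO$, two points $x_0,x_1:A\to\OO$, an element $t\in\varpi A$ with $x_0(t)=0$ and $x_1(t)=\pi$, and representations $\rho_v:G_{L_v}\to\GL_n(A)$, such that:
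\begin{itemize}
\item[(a)] $x_i\circ\rho_v=\rho_{i,v}$ for $i=0,1$;
\item[(b)] $\rho_v\bmod\varpi^M$ has open kernel for every $M$;
\item[(c)] for some interval $I$, every finite submodule of $\rho_v\bmod\varpi^M$ is $I$-semistable, for all $M$ and all $p$-adic $L_v$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $v$ and a family over $Y$, which we may assume normal. Multiply $Y$ by a large connected affinoid of $\GL_n$ and conjugate the family by the tautological matrix. We may then assume that two rational fibres are \emph{equal} to the given matrix representations. Enlarge $L_v$ so that the family is congruent to $1$ modulo $\varpi\OO(Y)^\circ$. It then defines a morphism from the universal lifting ring of the trivial representation to $\OO(Y)^\circ$. Let $R_v\subset\OO(Y)^\circ$ be the normalization of its image.

The ring $R_v$ embeds in the product of the residue fields of $Y$. By Chevalley's lemma, each of its finite quotients is a quotient of its image in a finite subproduct. So if $L_v$ is $p$-adic, the representation is $I$-semistable on each finite quotient of $R_v$, for an $I$ containing the weights.

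Let $R=(\widehat\bigotimes_vR_v)[[t]]$, with its two evident points $x_0,x_1$, and generic fibre $X$. Choose $j$ as in \eqref{exhaust}. Make a totally ramified extension of $\OO$ of degree $2j$, and let $\varpi$ now denote the new uniformizer. The generic fibre of
$$R[[z_1,\dots,z_b]]/(f_i-\varpi z_i)$$
is the open subspace $|f_i|<|\varpi|$ of $X$, which contains $X(j)$. So $x_0$ and $x_1$ lie on one irreducible component of it. By \cite[Thm.~2.3.1]{Co}, this component comes from an $\OO$-flat domain quotient $A$ of the displayed ring.

We have $f_i\in\varpi A$. This gives (b), and $t\in\varpi A$. A finite submodule of $(A/\varpi^M)^n$ embeds in $(A/\mathfrak b)^n$ for some open ideal $\mathfrak b$, and $A/\mathfrak b$ is a finite $R_v$-module. This gives (c).
\end{proof}

\subsection{Two lemmas}

\begin{lemma}\label{detect}
Let $r:G_F\to\GG_n(A/\varpi^s)$ be polarized with open kernel, and let $D$ be an $A/\varpi^s$-module. Let $e\geq0$ be such that the $A$-span of $\rho(H)$ contains $\varpi^eM_n(A/\varpi^s)$, and such that $\varpi^e\in(\eps(\gamma)-1)\OO$ for some $\gamma\in G_K$. Let $z$ be a locally constant cocycle of $G_F$ in $\ad r\otimes D(1)$. If $\tr(z(\sigma)\rho(\sigma))=0$ for all $\sigma\in H$, then $\varpi^{5e}$ kills the class of $z$.
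\end{lemma}

\begin{proof}
The map $d(\sigma)=z(\sigma)\rho(\sigma)$ extends to a derivation $d:A[H]\to M_n(D)$ with $\tr d=0$. If $\rho(x)=0$, then $\tr(d(x)\rho(x'))=\tr d(xx')=0$ for all $x'$, so $\varpi^ed(x)=0$.

Choose $x_{ab}\in A[H]$ with $\rho(x_{ab})=\varpi^eE_{ab}$, and put $X=\sum_bd(x_{b1})\rho(x_{1b})$. If $\sigma\in H$ and $\rho(\sigma)=(g_{ab})$, then $\sigma x_{b1}-\sum_ag_{ab}x_{a1}$ lies in the kernel of $\rho$. Apply $\varpi^ed$, multiply on the right by $\rho(x_{1b})$, and sum over $b$. We get
$$\varpi^{3e}d(\sigma)=\varpi^e\bigl(X\rho(\sigma)-\rho(\sigma)X\bigr).$$
So $\varpi^{3e}z$ is a coboundary on $H$, and its class is inflated from $H^1(G_F/H,M_n(D)(1)^H)$. If $X'$ is $H$-invariant, then $\varpi^eX'$ is scalar. Hence $\varpi^e(\gamma-\eps(\gamma))$ kills the invariants. As $G_F/H$ is abelian, $\gamma-1$ kills the $H^1$. Therefore so does $\varpi^e(\eps(\gamma)-1)$.
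\end{proof}

The next lemma is a variant of \cite[Prop.~3.2]{Ca2}.

\begin{lemma}\label{MB}
Let $\mathbf E\to\Gamma$ be a surjection of compact $p$-adic Lie groups with finite kernel $U$, and let $\phi:G_F\to\Gamma$ be a continuous surjection. Assume that the image of each complex conjugation has a lift of order at most $2$. Then there are a totally real extension $F'/F$ and a continuous surjection $\psi:G_{F'}\to\mathbf E$ lifting $\phi|G_{F'}$.
\end{lemma}

\begin{proof}
The Frattini subgroup of $\mathbf E$ is open. Dividing by an open normal subgroup of it which meets $U$ trivially, we may assume that $\mathbf E$ is finite. Let $V$ be a faithful representation of $\mathbf E$ over $\Q$, and $V^\circ$ the open set where the action is free. Let $X$ be the twist of $V^\circ/U$ by $\phi$. It is smooth and geometrically connected.

A point of $X(L)$ defines a lift of $\phi|G_L$, up to conjugation by $U$. Every lift arises in this way, by Hilbert's Theorem 90. If $L$ is a local field, the lift is a locally constant function of the point.

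At each real place choose a lift. For each $g\in\mathbf E$, choose a new finite place whose Frobenius maps to the image of $g$, and the unramified lift sending it to $g$. Moret-Bailly's theorem \cite[Prop.~3.1.1]{BLGGT} gives an extension $F'$ in which all these places split, and a point of $X(F')$ inducing these local lifts. The image of the corresponding $\psi$ meets every conjugacy class, so it is all of $\mathbf E$.
\end{proof}

\section{Proof of the lifting theorem}

\subsection{Proof of Theorem~\ref{lifting} under special hypotheses}

\subsubsection{Some special hypotheses}

\begin{itemize}
\item[(H1)] The degree $[F:\Q]$ is even. The $r_i$ are unramified outside a finite set $S$ of finite places, which contains the places above $p$ and whose elements split in $K$. The representation $\rho_1$ is attached to a cuspidal $\Pi$ which has Iwahori-fixed vectors at every finite place.
\end{itemize}
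For a place $v$ split in $K$, we choose a place of $K$ above it and regard $G_v$ as a subgroup of $G_K$.
\begin{itemize}
\item[(H2)] There are $A$, $x_0$, $x_1$ and $\rho_v:G_v\to\GL_n(A)$, for $v\in S$, satisfying (a), (b), (c) of Lemma~\ref{base} for the pairs $\rho_i|G_v$. If $J=\ker x_0\cap\ker x_1$, the pair $(r_0,r_1)$ defines a representation $r_J:G_F\to\GG_n(A/J)$.
\item[(H3)] There is an integer $e\ge1$, with $\varpi^e\in(\eps(\gamma)-1)\OO$ for some $\gamma\in G_K$, which has the following property. Put
$$C=5e,\qquad s=2C+1,\qquad N=4C+1.$$
There is a polarized $r^\flat:G_{F,S}\to\GG_n(A/\varpi^N)$ with open kernel such that $r^\flat\equiv r_J\bmod J$, that $\rho^\flat|G_v=\rho_v\bmod\varpi^N$ for $v\in S$, and that the $A$-span of $\rho^\flat(H)$ contains $\varpi^eM_n(A/\varpi^N)$.
\end{itemize}
Note that $\varpi^e\in2\OO$. Also $J\cap\varpi^MA=\varpi^MJ$ for all $M$, because $A/J$ is flat over $\OO$.

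\subsubsection{The theorem}

\begin{theorem}\label{special}
If {\rm(i)}, {\rm(H1)}, {\rm(H2)} and {\rm(H3)} hold, then $\rho_0$ is automorphic.
\end{theorem}

\subsubsection{The auxiliary primes}

Fix a place $v_a\notin S$, split in $K$, which will only serve to make the level small. Put $S'=S\cup\{v_a\}$.

Let $L_0$ be the field cut out by $r^\flat$ and $\zeta_{p^s}$. Let $L_1$ be its maximal abelian extension of exponent dividing $p^s$ unramified outside $S$ and infinity. It is a finite Galois extension of $F$. By (i), we can choose $\sigma_1,\dots,\sigma_q\in H$ which represent \emph{all} the elements of the image of $H$ in $\Gal(L_1/F)$, and such that each $\rho_1(\sigma_i)$ has distinct eigenvalues.

For each $m\ge N$, Chebotarev's theorem gives a set $Q=Q_m=\{v_1,\dots,v_q\}$ of places outside $S'$, split in $K$, with arithmetic Frobenius elements $\Phi_i\in G_{v_i}$, such that:
\begin{itemize}
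\item the norm $\mathrm Nv_i$ is congruent to $1$ modulo $p^{3m}$;
\item $\Phi_i$ and $\sigma_i$ have the same image in $\Gal(L_1/F)$ and under $\rho_1\bmod\varpi^m$.
\end{itemize}
Let $\Sigma_i$ be an element of inertia at $v_i$ which generates its tame quotient. The number $q$ may be very large, but it does not depend on $m$.

\subsubsection{The family of Galois representations}

\begin{prop}\label{path}
For each $m\geq N$ there is a polarized representation $r^{(m)}:G_{F,S\cup Q_m}\to\GG_n(A/\varpi^m)$ with open kernel, such that:
\begin{itemize}
\item[(a)] $r^{(m)}\equiv r_J\bmod J$ and $r^{(m)}\equiv r^\flat\bmod\varpi^s$;
\item[(b)] for $v\in S$, $\rho^{(m)}|G_v$ is conjugate to $\rho_v$ under $1+M_n(\varpi^sJ)$;
\item[(c)] $\rho^{(m)}$ is tame at $v_i$, and $\rho^{(m)}(\Sigma_i)=1+a_i\rho^{(m)}(\Phi_i)$ with $a_i\in\varpi^sJ$.
\end{itemize}
\end{prop}

\begin{proof}
Put $\ga=J/\varpi^sJ$ and $W=\ad r^\flat\otimes\ga$. This is a discrete module, and a union of finite submodules. Poitou--Tate duality therefore applies to it, by passage to the limit. Its Cartier dual is $W^*=\ad r^\flat\otimes D(1)$, with $D=\Hom(\ga,\Q_p/\Z_p)$.

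\emph{Step 1: two groups killed by $\varpi^C$.} For $v\in S$ put $\mathcal L_v=0$. Let $\mathcal L_{v_i}\subset H^1(G_{v_i},W)$ consist of the classes of the cocycles $z$ with $z(\Sigma_i)\in\ga\cdot\rho^\flat(\Phi_i)$. All such values occur, since they are fixed by $\Phi_i$ and $\mathrm Nv_i\equiv1\bmod p^s$. The orthogonal of $\mathcal L_{v_i}$ consists of the unramified classes $z^*$ with $\tr(z^*(\Phi_i)\rho^\flat(\Phi_i))=0$.

Let $z^*$ be a cocycle of $G_{F,S}$ in $W^*$ which satisfies this for all $i$. It factors through $\Gal(L_1/F)$, so $\tr(z^*(\sigma)\rho^\flat(\sigma))=0$ for all $\sigma\in H$. By Lemma~\ref{detect}, its class is killed by $\varpi^C$. By duality, $\varpi^C$ kills the two groups
\begin{align*}
&\ker\Bigl(H^2(G_{F,S\cup Q},W)\to\bigoplus_{v\in S\cup Q,\ v|\infty}H^2(G_v,W)\Bigr),\\
&\mathrm{coker}\Bigl(H^1(G_{F,S\cup Q},W)\to\bigoplus_{v\in S\cup Q}H^1(G_v,W)/\mathcal L_v\Bigr).
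\end{align*}

\emph{Step 2: Newton's method.} Call \emph{$M$-solution} a representation over $A/\varpi^M$ with the properties of the statement. Then $r^\flat$ is an $N$-solution, with $a_i=0$. Let $r$ be an $M$-solution, with $N\le M<m$. We construct an $(M+1)$-solution. All the lifts below are polarized and congruent to $r_J$ modulo $J$.

For $M'\geq M-2C$, the ideal $\ga(M')=\varpi^{M'}J/\varpi^{M'+s}J$ has square zero, since $M'\ge s$. Division by $\varpi^{M'}$ identifies it with $\ga$. Lifting from $A/\varpi^{M'}$ to $A/\varpi^{M'+s}$ is thus governed by the cohomology of $W$. The natural maps
$$\ga(M)\to\ga(M-C)\to\ga(M-2C)$$
are each identified with multiplication by $\varpi^C$.

At each $v\in S\cup Q$, the representation $r|G_v$ has a lift modulo $\varpi^{M+s}$ satisfying (b) or (c); we fix one and call it \emph{good}. For $v\in S$, lift the conjugating matrix. For $v_i$, lift $\rho(\Phi_i)$ and $a_i$. The matrix $1+a_i\rho(\Phi_i)$ commutes with $\rho(\Phi_i)$ and its order divides $p^M$, so the tame relation holds. Lifts also exist at the real places.

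So the obstruction to lifting $r$ modulo $\varpi^{M+s}$ lies in the first group of Step 1, and its image in the cohomology with coefficients $\ga(M-C)$ is zero. This image is the obstruction to lifting $r\bmod\varpi^{M-C}$ to $A/\varpi^{M-C+s}$. Let $r'$ be such a lift.

At each $v\in S\cup Q$, the representation $r'$ differs from the good lift by a cocycle with coefficients $\ga(M-C)$. Push these cocycles to $\ga(M-2C)=\varpi^{M-2C}J/\varpi^{M+1}J$. Their class in the second group of Step 1 becomes zero. Hence we can modify $r'\bmod\varpi^{M+1}$ by a global cocycle, so that at each $v$ it differs from the good lift by a cocycle with class in $\mathcal L_v$.

For $v\in S$ this gives (b). At $v_i$, let $z$ be the cocycle, with $z(\Sigma_i)=b\,\rho(\Phi_i)$. Since $a_i$ kills $\ga$, twisting by $z$ preserves (c), with $a_i$ replaced by $a_i+b$. Finally (a) holds because $M-2C\geq s$.
\end{proof}

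\subsubsection{The family of automorphic forms}

By (H1), there is a unitary group $G$ in $n$ variables for $K/F$ which is compact at infinity and quasi-split at all finite places, and $\Pi$ descends to $G$ \cite{La}. Let $U$ be a level which is Iwahori at $S$, hyperspecial outside $S'$, and so small at $v_a$ that its conjugates meet $G(F)$ trivially. For $V\subset U$, let $\MM(V)$ be the $\OO$-module of algebraic automorphic forms of level $V$ and of the weight of $\Pi$ \cite[\S3.3]{CHT}, localized at the maximal ideal defined by $\bar\rho_1$. Let $\mathbf T(V)$ be the algebra generated by the Hecke operators at the split places outside $S'\cup Q$.

In the levels that we use, each eigenform $f$ has a semisimple representation $\rho_f$ of $G_K$ with $\rho_f^c\simeq\rho_f^\vee\eps^{1-n}$. It is semistable at $p$, with the weights of $\rho_1$. At the split places not above $p$, it is compatible with the local Langlands correspondence up to semisimplification. It is automorphic if it is irreducible. For all this see \cite{La}, \cite[Thm.~2.3]{Gu} and \cite[Thm.~2.1.1]{BLGGT}. The reduced algebra $\mathbf T(V)$ carries a determinant in the sense of \cite{Ch} interpolating the $\rho_f$. We write $T$ for its trace.

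Let $U_0\subset U$ be the subgroup which is Iwahori at $Q$. Let $U_1$ be the kernel of
$$U_0\to\Delta=\prod_{i}\bigl(k(v_i)^\times/p^{2m}\bigr)^n.$$
Put $\Lambda=\OO[[y_1,\dots,y_q]]$, with maximal ideal $\gn$, and let $d$ be the rank of $\MM(U)$.

\begin{prop}\label{family}
For each $m$ there is a module $P_m$ over $\mathbf T(U_1)\otimes\Lambda$, of finite cardinality, such that:
\begin{itemize}
\item[(a)] there is a Hecke-equivariant surjection $\MM(U)\to P_m/(y)P_m$;
\item[(b)] for each $j$, and $m$ large enough, $P_m/\gn^jP_m$ is free of rank $d$ over $\Lambda/\gn^j$;
\item[(c)] on $P_m$ we have $T(\Sigma_i\Phi_i^b)=T(\Phi_i^b)+2y_iT(\Phi_i^{b+1})$ for all $i$ and all $b\geq0$.
\end{itemize}
\end{prop}

\begin{proof}
Put $\MM_1=\MM(U_1)/p^m$ and $\MM_0=\MM(U_0)/p^m$. Since $U$ is small, $\MM_1$ is free over $(\OO/p^m)[\Delta]$, and the trace identifies its $\Delta$-coinvariants with $\MM_0$.

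\emph{Step 1: the Hecke algebra at $Q$.} Let $v=v_i$. The Hecke algebra of $\GL_n(F_v)$ of level $U_{1,v}$ has a basis $T_w$ indexed by the group
$$\bigl(F_v^\times/(\OO_{F_v}^\times)^{p^{2m}}\bigr)^n\rtimes S_n.$$
Its relations \cite{Vi} are $T_wT_{w'}=T_{ww'}$ when the lengths add, and $T_u^2=\mathrm Nv\,T_{u^2}+c_uT_u$ for $u$ lifting a simple affine reflection. Here $c_u$ is a sum over $k(v)^\times$ of elements of $\Delta$, in which each term occurs $(\mathrm Nv-1)/p^{2m}$ times. Thus $c_u\equiv0$ and $\mathrm Nv\equiv1$ modulo $p^m$. So modulo $p^m$ the Hecke algebra is the group algebra.

Let $\delta_{i,a}$ and $\varphi_{i,a}$, for $1\le a\le n$, be the elements of the $a$-th factor of the torus that correspond to $\Sigma_i$ and $\Phi_i$ by class field theory. They act on $\MM_1$ and commute with each other. The $\delta_{i,a}$ generate $\Delta$. The group $\gS=S_n^q$ also acts, and permutes the indices $a$. All these operators commute with $\mathbf T(U_1)$.

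Bernstein's elements reduce modulo $p^m$ to the elements of the torus. Their symmetric functions are central, and act on an irreducible representation through its cuspidal support (see \cite[\S2.2]{ACC}). So local-global compatibility gives, on $\MM_1$,
\begin{equation}\label{lgc}
T(\Sigma_i^{b'}\Phi_i^b)=\sum_{a}\delta_{i,a}^{b'}\,\varphi_{i,a}^b.
\end{equation}

\emph{Step 2: imposing \eqref{chart}.} Let $\Lambda_m=\Lambda/(p^m,(y)^m)$. On $\MM_1\otimes\Lambda_m$ we have $(1+2y_i\varphi_{i,a})^{p^{2m}}=1$, because $p^m$ divides $\binom{p^{2m}}{j}$ for $0<j<m$. So the operators
$$\delta_{i,a}\,(1+2y_i\varphi_{i,a})^{-1}$$
define a new $\Lambda_m$-linear action of $\Delta$, congruent to the old one modulo $(y)$. For this action $\MM_1\otimes\Lambda_m$ is still free over $\Lambda_m[\Delta]$: a basis modulo $(y)$ lifts to a set of generators, which is a basis by counting.

Let $Y$ be the module of coinvariants for the new action. It is free over $\Lambda_m$, and $Y/(y)Y=\MM_0$. On it, $\delta_{i,a}=1+2y_i\varphi_{i,a}$. The group $\gS$ acts on $Y$, as it permutes the relations. Let $Z$ be the module of $\gS$-coinvariants of $Y$, and put
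$$P_m=2Z.$$
Then (c) follows from \eqref{lgc}.

\emph{Step 3: proof of {\rm(a)}.} As an $\gS$-module, $\MM_0$ is a direct summand of a sum of copies of $(\OO/p^m)[\mathcal B]$, where $\mathcal B$ is the product of the flag varieties of the $\GL_n(k(v_i))$. The trace $\MM_0\to\MM(U)/p^m$ is induced by the sum of the coefficients. It is surjective and $\gS$-invariant.

A simple reflection $u$ sends a flag to the sum of the other flags on the projective line of type $u$ through it. So if $x,x'$ lie on such a line,
$$(T_u-1)(x-x')=2(x'-x).$$
Any two flags are joined by a chain of such lines. Hence twice the kernel of the trace lies in $\sum_u(T_u-1)\MM_0$.

Let $x\in\MM_1$ have trace zero in $\MM(U)/p^m$. By the above, $2x$ is a sum of elements $(w-1)x'$ and $(\delta_{i,a}-1)x'$, with $w\in\gS$. In $Z$ the former vanish, and the latter equal $2y_i\varphi_{i,a}x'$, which lies in $(y)P_m$. So $x\mapsto2x$ induces a map $\MM(U)/p^m\to P_m/(y)P_m$. It is surjective, since $\MM_1$ generates $Z$.

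\emph{Step 4: proof of {\rm(b)}.} Let $x_1,\dots,x_d\in\MM_1$ lift a basis of $\MM(U)$. By (a), the $2x_l$ generate $P_m$. Suppose that $\sum_lh_l\cdot2x_l=0$ in $Z$, with $h_l\in\Lambda$. Put $x_l'=2\sum_{w\in\gS}wx_l\in Y$. Then $\sum_lh_lx_l'=0$ in $Y$. The images of the $x'_l$ in $\MM(U)/p^m$ are $2|\gS|$ times a basis.

Let $p^f$ be the $p$-part of $2|\gS|$. We claim that $h_l\in(p^{m-jf})+(y)^j$ for all $j\leq m/(f+1)$. Assume this for some $j$, and reduce the relation modulo $p^{m-jf}$ and $(y)^{j+1}$. Since $Y$ is free, the coefficients of each monomial of degree $j$ in the $h_l$ give a relation among the $x_l'$ in $\MM_0/p^{m-jf}$. Taking the trace, we see that these coefficients are divisible by $p^{m-(j+1)f}$. This proves the claim. As $f$ does not depend on $m$, (b) follows.
\end{proof}

\subsubsection{End of the proof}

Let $\bar L$ be the field cut out by $\bar r_1$ and $\zeta_p$. Let $\Gamma_m$ be the Galois group over $F$ of the maximal pro-$p$ extension of $\bar L$ unramified outside $S'\cup Q_m$ and infinity. Define $\Gamma_\emptyset$ in the same way, without $Q_m$. The representation $r^{(m)}$ and the determinant on $\mathbf T(U_1)$ factor through $\Gamma_m$.

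By class field theory the number of generators of $\Gamma_m$ is bounded. So by Gasch\"utz's lemma there is a free profinite group $\FF$ of finite rank, with surjections $\FF\to\Gamma_m$ which all lift one surjection $\FF\to\Gamma_\emptyset$. Let $\FF_K\subset\FF$ be the subgroup of index $2$ corresponding to $K$. The universal deformation ring $\mathcal R$ of the determinant of $\bar\rho_1$ on $\FF_K$ is noetherian \cite[\S3]{Ch}. Put $\mathbf R=\mathcal R[[y_1,\dots,y_q]]$.

Propositions~\ref{family} and~\ref{path} give continuous morphisms
$$\alpha_m:\mathbf R\to\End(P_m),\qquad\beta_m:\mathbf R\to A/\varpi^m,$$
where $\beta_m(y_i)=a_i/2\in\varpi J$. There are only finitely many continuous morphisms from $\mathbf R$ to a given finite ring. Passing to a subsequence, we may therefore assume that $\alpha_m\bmod\gn^j$, written in the basis $(2x_l)$, and $\beta_m\bmod\gm_A^j$ are eventually constant for every $j$. In the limit we obtain
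$$\alpha:\mathbf R\to M_d(\Lambda),\qquad\beta:\mathbf R\to A.$$
Modulo $(y)$, the morphism $\alpha$ is the action on $\MM(U)$. The point $x_i\circ\beta$ kills the $y$'s and gives the determinant of $\rho_i$. We may also assume that lifts $\Sigma_{i,m},\Phi_{i,m}\in\FF_K$ of $\Sigma_i,\Phi_i$ converge, say to $\Sigma_{i,\infty},\Phi_{i,\infty}$.

Put $\mathbf S=\mathbf R/(\ker\alpha\cap\ker\beta)$ and $\mathbf T=\mathbf R/\ker\alpha$. Let $\gp$ be the kernel of $x_1\circ\beta$. It contains $\ker\alpha$, because $\Pi$ contributes to $\MM(U)$.

\begin{lemma}\label{rigid}
The maximal ideal of $\mathbf S_\gp$ is generated by $y_1,\dots,y_q$.
\end{lemma}

\begin{proof}
Let $\xi^2=0$, and let $\lambda:\mathbf S\to E[\xi]$ be an $\OO$-algebra morphism which lifts $x_1\circ\beta$ and kills the $y_i$. We must show that $\lambda$ takes its values in $\OO$. As $\gp/\gp^2$ is finite over $\OO$, we may rescale $\xi$ so that $\lambda$ is a continuous map to $\OO[\xi]$. Since $\rho_1$ is absolutely irreducible, the determinant defined by $\lambda$ comes from a continuous deformation $\tilde\rho:\FF_K\to\GL_n(E[\xi])$ of $\rho_1$ \cite[Thm.~2.22]{Ch}. Let $\tilde T$ be its trace. By Chevalley's lemma:
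\begin{itemize}
\item[$(*)$] for each $j$, and $m$ large enough, $\lambda\bmod\varpi^j$ factors through the image of $(\alpha_m,\beta_m)$.
\end{itemize}
In particular $\tilde T\bmod\varpi^j$ factors through $\Gamma_m$ for large $m$, and $\tilde\rho^c\simeq\tilde\rho^\vee\eps^{1-n}$.

\emph{The representation $\tilde\rho$ is unramified at the auxiliary primes.} Write $\tilde\rho(\Sigma_{i,\infty})=1+\xi X$. The tame relation holds in $\Gamma_m$, and $\mathrm Nv_i\to1$. By $(*)$ and the non-degeneracy of the trace, $X$ commutes with $\rho_1(\Phi_{i,\infty})=\rho_1(\sigma_i)$. The identity of Proposition~\ref{family}(c) also holds for $\tr\rho^{(m)}$, by Proposition~\ref{path}(c). Since $\lambda(y_i)=0$, it gives $\tr(X\rho_1(\sigma_i)^b)=0$ for all $b\ge0$. As $\rho_1(\sigma_i)$ has distinct eigenvalues, $X=0$.

By uniform continuity, for given $j$ and large $m$, the function $\tilde T\bmod\varpi^j$ is invariant under translation by $\Sigma_{i,m}$. It is a conjugate self-dual class function, so it is invariant under all the $\FF$-conjugates of $\Sigma_{i,m}$. These generate the kernel of $\Gamma_m\to\Gamma_\emptyset$. So $\tilde T\bmod\varpi^j$ factors through $\Gamma_\emptyset$ for all $j$, and $\tilde\rho$ is a representation of $G_{K,S'}$.

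\emph{The representation $\tilde\rho$ is semistable at $v|p$.} For a function $T'$ on $G_K$ with values in an $\OO$-module, let $V(T')$ be the $\OO$-span of its right translates, viewed as a $G_v$-module. Enlarge $I$ so that it contains the weights of $\rho_1$. The module $V(T)$ is a lattice in a subquotient of a sum of representations $\rho_f$. The module $V(\tr\rho^{(m)})$ is a quotient of the finite submodule $\OO[\rho^{(m)}(G_K)]$ of $M_n(A/\varpi^m)$, so it is $I$-semistable by (H2). By $(*)$, $V(\tilde T\bmod\varpi^j)$ is a subquotient of the sum of these two modules. Hence every finite quotient of the lattice $V(\tilde T)$ is $I$-semistable, and $V(\tilde T)[1/p]$ is semistable by Liu's theorem. This space is isomorphic to the algebra $E[\tilde\rho(G_K)]$, so $\tilde\rho$ is a quotient of a sum of copies of it.

The class of $\tilde\rho$ in $H^1(G_{K,S'},\ad\rho_1\otimes E)$ is invariant under $\Gal(K/F)$, by conjugate self-duality. So it comes from $H^1(G_{F,S'},\ad r_1\otimes E)$, and it lies in $H^1_g$ above $p$. By (B) it is zero. The coefficients of the characteristic polynomials generate $\mathcal R$ topologically, so $\lambda$ takes its values in $\OO$.
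\end{proof}

The ring $\mathbf T$ is finite and torsion-free over $\Lambda$, and $\gp$ lies over $(y)$. Hence $\mathbf T_\gp$ has dimension $q$. It is a quotient of $\mathbf S_\gp$, whose maximal ideal has $q$ generators by Lemma~\ref{rigid}. So $\mathbf S_\gp$ is regular and equal to $\mathbf T_\gp$.

Thus for each $f\in\ker\alpha$ there is $f'\notin\gp$ with $\beta(ff')=0$. We have $\beta(f')\neq0$, and $A$ is a domain, so $\beta(f)=0$. Therefore $x_0\circ\beta$ is a point of the support of the $\mathbf R$-module $\Lambda^d$. It kills the $y_i$, so it lies in the support of $\Lambda^d/(y)=\MM(U)$. This means that $\rho_0\simeq\rho_f$ for an eigenform $f$ of level $U$. As $\rho_0$ is irreducible, it is automorphic. This proves Theorem~\ref{special}.

\subsection{Removal of the hypotheses (H1), (H2) and (H3)}

Let $r_0,r_1$ be as in Theorem~\ref{lifting}, and let $\pi$ be the present uniformizer of $\OO$. Let $S$ consist of the places above $p$ and the finite places where $r_0$ or $r_1$ ramifies. Apply Lemma~\ref{base} to the pairs $\rho_i|G_w$, for the places $w$ of $K$ above $S$. We get $A$, $x_0$, $x_1$, $t$, and families $\rho_w$ defined on open subgroups of the $G_w$.

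Put $B=\OO[[t]]$ and $\theta=t(t-\pi)$. The ring $B/\theta$ is the ring of pairs of elements of $\OO$ congruent modulo $\pi$. So $(r_0,r_1)$ takes its values in $\GG_n(B/\theta)$. The map $B\to A$ sends $\theta$ into $J$, which defines $r_J$. It sends $\gm_B$ into $\varpi A$.

The ring $B/\theta$ contains $(\pi,0)$ and $(0,\pi)$. So by (i) there is an $e\geq1$ such that the $B$-span of $(\rho_0,\rho_1)(H)$ contains $\varpi^eM_n(B/\theta)$. Increase $e$ so that $\varpi^e\in(\eps(\gamma)-1)\OO$ for some $\gamma\in G_K$, and put $N=20e+1$. These integers depend only on the group
$$\Gamma=(r_0,r_1,\eps)(G_F),$$
which will not change when we enlarge $F$.

Let $B_N=B/\gm_B^N$. Let $\mathbf E$ be the group of pairs $(\gamma,g)\in\Gamma\times\GG_n(B_N)$ such that $g$ and $\gamma$ have the same image in $\GG_n(B_N/\theta)$, and $\nu(g)=(\eps^{1-n}\eta^n)(\gamma)$. It is an extension of $\Gamma$ by the finite group $1+\theta M_n(B_N)$. Complex conjugations lift to involutions of $\mathbf E$. By Lemma~\ref{MB}, after enlarging $F$, there is a surjection $\psi:G_F\to\mathbf E$ lifting $(r_0,r_1,\eps)$. Composing it with $B_N\to A/\varpi^N$ gives a polarized representation $r^\flat$, with open kernel and congruent to $r_J$ modulo $J$.

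The group $\psi(H)$ is the kernel of $(\eps,\eta)$ on $\mathbf E$. It contains $1+\theta M_n(B_N)$, and it maps onto $(\rho_0,\rho_1)(H)$. Hence the span of $\rho^\flat(H)$ contains $\varpi^eM_n(A/\varpi^N)$.

The Frattini subgroup of $\mathbf E$ is open. So $\psi$ stays surjective over any extension of $F$ linearly disjoint from a certain finite extension. By \cite[Lemma~4.1.2]{CHT}, we can choose such an extension which is totally real, of even degree, and has completions as large as we like at finitely many finite places. We choose it so that:
\begin{itemize}
\item the places above $S$ split in $K$;
\item at these places, $\rho_1$ is semistable or unipotently ramified, the families $\rho_w$ are defined, and both $\rho_w\bmod\varpi^N$ and $\rho^\flat$ are trivial;
\item $r^\flat$ is unramified at all other finite places.
\end{itemize}
The second condition can be met by Lemma~\ref{base}(b). Here, if the decomposition group at a new place lies in $gG_wg^{-1}$, with $g$ in the original $G_K$, we transport $\rho_w$ to it by conjugating with a matrix of $\GL_n(B)$ that lifts $(\rho_0,\rho_1)(g)$.

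Finally, by (iii) and (A), we can enlarge $F$ once more, keeping $\psi$ surjective, so that $\rho_1$ is automorphic. Now (i), (H1), (H2) and (H3) hold, and Theorem~\ref{lifting} follows from Theorem~\ref{special}. \qed

\section{Proof of the main theorem}

\subsection{Two sources of Hilbert modular forms}

The first source is the work of Kisin, Pa\v sk\=unas, Hu--Tan and Tung on the Breuil--M\'ezard conjecture, which we use in the following form.

\begin{theorem}[\cite{Ki,Pa,HT,Tu1,Tu2}]\label{local}
Let $\sigma:G_{\Q_p}\to\GL_2(\Qpb)$ be de Rham with distinct Hodge--Tate weights. There are a totally real field $F$ in which $p$ splits completely, and a cuspidal Hilbert eigenform $g$ over $F$ without complex multiplication, with the following property. For every $v|p$, the representation $\rho_g|G_v$ and a twist of $\sigma$ lie on the same geometric irreducible component of a potentially semistable deformation ring.
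\end{theorem}

Let us say how to read this in those papers. There is a totally real $F$ in which $p$ splits, and a modular residual representation of $G_F$ with non-solvable image whose restrictions at $p$ are the reduction of $\sigma$. See \cite[Prop.~3.2]{Ca2} and \cite[Appendix~A]{GK} for $p>2$, and \cite{Tu2} for $p=2$. Consider the patched module of quaternionic forms for this representation and the type of $\sigma$. Its support is the whole spectrum of the patched deformation ring. For $p=2$ this is the main theorem of \cite{Tu2}. For $p>2$ it is deduced from the Breuil--M\'ezard conjecture in \cite[\S2.2]{Ki} (see also \cite[Appendix~B]{GK} and \cite[Prop.~6.2]{HT}), and that conjecture holds in all cases \cite{Tu1}. The patched module is finite free over the ring of diamond operators. So every component maps onto the spectrum of that ring, and therefore contains a classical point.

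The second source combines Taylor's construction \cite{Ta1} with the congruences of Hida and of Skinner--Wiles \cite{SW}. We give the argument, since we need it for all $p$ and all residual representations.

\begin{lemma}\label{companion}
Let $\bar\sigma:G_F\to\GL_2(\overline{\mathbb F}_p)$ satisfy $\det\bar\sigma(c)=-1$ for every complex conjugation $c$. Let $\Theta$ be a non-empty finite set of finite places not above $p$, and let $k\ge2$. There are a totally real extension $F'/F$ and a cuspidal Hilbert eigenform $f$ of parallel weight $k+1$ over $F'$ such that:
\begin{itemize}
\item[(a)] $\bar\rho_f$ and $\bar\sigma|G_{F'}$ have the same semisimplification;
\item[(b)] $\rho_f$ is ordinary of weight $k$ at every place above $p$;
\item[(c)] at a finite place not above $p$, $\rho_f$ has non-zero monodromy if and only if the place lies above $\Theta$.
\end{itemize}
\end{lemma}

\begin{proof}
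We enlarge $F$ freely. The character $\omega^{-1}\det\bar\sigma$ is totally even, so we may assume that it is trivial. Choose a totally real field $M$ and a prime $\lambda|p$ of $M$, unramified, over whose residue field $\bar\sigma$ is defined. Consider the moduli space of polarized abelian varieties with real multiplication by $\OO_M$, together with a symplectic isomorphism of the $\lambda$-torsion with $\bar\sigma$. We rigidify it by an auxiliary odd level structure, modelled on an elliptic curve over $\Q$.

This space is smooth and geometrically connected. It has real points $\mathcal E\otimes\OO_M$, with $\mathcal E$ a real elliptic curve; when $p=2$, both possible classes of $\bar\sigma(c)$ occur in this way. Over a finite extension of any $F_v$, a Tate curve gives a point with totally toric reduction. By Moret-Bailly's theorem we may assume that there is an $F$-point with totally toric reduction above $\Theta$ and $p$. By (A) we may assume that it is modular. We obtain a form $f_0$ of parallel weight $2$ which satisfies (a) and is Steinberg above $\Theta$ and $p$.

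After a solvable base change, $[F:\Q]$ and $|\Theta|$ are even, and $f_0$ has Iwahori-fixed vectors everywhere. In particular it is ordinary at $p$. We may also assume that $\mathrm Nv\equiv1\bmod4p$ for $v$ in the set $\Theta'$ of the ramified places of $f_0$ outside $\Theta$ and $p$. For $v\in\Theta'$, choose a character $\chi_v$ of $k(v)^\times$, of $p$-power order, with $\chi_v^2\neq1$.

Transfer $f_0$ to the definite quaternion algebra whose finite ramification is $\Theta$. Take the level which is Iwahori at $\Theta'$, upper unipotent modulo $p^a$ at $p$, and maximal elsewhere. For large $a$, the arithmetic stabilizers consist of central units of norm $1$. They act trivially on the coefficient modules considered here, so the spaces of forms commute with reduction modulo $\varpi$.

Consider the forms of parallel weight $k+1$ on which the Iwahori subgroup at $v\in\Theta'$ acts by $(\chi_v,\chi_v^{-1})$. Modulo $\varpi$ these characters are trivial, and the ordinary part does not depend on the weight \cite{Hi}. So there is an ordinary eigenform $f$ of this kind congruent to $f_0$. As $k+1>2$, it corresponds to a cusp form. It satisfies (b) by \cite{Wi}. It is Steinberg at $\Theta$, a principal series at $\Theta'$, and unramified at the other places prime to $p$.
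\end{proof}

\subsection{End of the proof}\label{end}

Suppose that $\rho$ is as in Theorem~\ref{main}, and even. Let $k_0>0$ be the difference of its Hodge--Tate weights.

\subsubsection{The adjoint representation}

We may assume that $\OO$ contains $\sqrt2$ and $\sqrt{-1}$. Then $\GL_2(\OO)$ acts, by $\mathrm{Sym}^2\otimes\det^{-1}$, on the lattice spanned by $e_1^2$, $\sqrt2e_1e_2$ and $e_2^2$. The invariant form on this lattice is the sum of a hyperbolic plane and $\langle-1\rangle$, so it has an orthonormal basis. Thus $\Ad:\GL_2\to\SO_3$ is defined over $\OO$, for the sum of three squares, even if $p=2$.

The image of $\Ad\rho$ is Zariski dense in $\SO_3$. Indeed, it is infinite since $k_0>0$. So if it were not dense, $\rho$ would be induced from a de Rham character of a quadratic field with two distinct weights. That field would be imaginary, and $\rho$ would be odd.

\subsubsection{Choice of three forms}

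Let $g$ be given by Theorem~\ref{local} for $\sigma=\rho|G_{\Q_p}$. Let $\Theta_\rho$ and $\Theta_g$ be the sets of places prime to $p$ where $\rho$ and $\rho_g$ have non-zero monodromy. Let $\Theta_0$ be the set of places above a prime different from $p$, at which both are unramified. Fix $k>2k_0$. Applying Lemma~\ref{companion} twice, we find ordinary forms $f$ and $h$ of weight $k+1$ such that:
\begin{itemize}
\item $f$ is congruent to $g$, and has non-zero monodromy exactly above $\Theta_g\cup\Theta_0$;
\item $\bar\rho_h^{\rm ss}=1\oplus\omega$, and $h$ has non-zero monodromy exactly above $\Theta_\rho\cup\Theta_0$.
\end{itemize}
Neither has complex multiplication. Restrict the four representations to a common totally real field $F$ containing $\Q(\zeta_p)^+$. Fix a lattice in $\rho$. Since $\Ad\rho(c)=1$, the field cut out by $\Ad\bar\rho$ is totally real, and we take $F$ to contain it. Let $K=F(\zeta_p)$ if $p>2$, and $K=F(\sqrt{-1})$ if $p=2$. In both cases $\omega\equiv\eta\bmod\varpi$.

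After a ramified extension of $\OO$, we can choose lattices with semisimple reduction, and bases in which $\bar\rho_f=\bar\rho_g$ and $\bar\rho_h=\mathrm{diag}(1,\bar\eta)$. Define representations $G_F\to\SO_9(\OO)$ by
$$\tau_0=\Ad\rho\otimes\Ad\rho_f,\qquad\tau_1=\Ad\rho_h\otimes\Ad\rho_g.$$
The element $\jmath$ commutes with the orthogonal matrices and with the $(z,z^2)$. So we get polarized representations by setting
$$r_i(\gamma)=\bigl(\tau_i(\gamma)\eps(\gamma)^{-4},\ \eps(\gamma)^{-8}\bigr)\,\jmath^{\,n(\gamma)},\qquad\text{where }\eta(\gamma)=(-1)^{n(\gamma)}.$$

\subsubsection{The hypotheses of Theorem~\ref{lifting}}

The matrix $u=\Ad(\mathrm{diag}(1,-1))\bmod\varpi$ is an orthogonal involution, hence symmetric. It is the identity if $p=2$. So, enlarging $\OO$, there is $b\in\GL_3(\OO)$ with $\bar b\,u\,{}^t\bar b=1$. Replace $r_1$ by its conjugate under $b\otimes1$. On $G_K$, both $\bar\tau_0$ and $\bar\tau_1$ equal $1\otimes\Ad\bar\rho_g$, which commutes with $\bar b\otimes1$. Outside $G_K$, the conjugation replaces $u\otimes\Ad\bar\rho_g$ by $\bar b\,u\,{}^t\bar b\otimes\Ad\bar\rho_g=1\otimes\Ad\bar\rho_g$. Thus $\bar r_0=\bar r_1$.

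Both $\tau_i$ have the nine Hodge--Tate weights $\{0,\pm k_0\}+\{0,\pm k\}$, which are distinct. In each $\tau_i$, the two factors have dense image in $\SO_3$ and have different weights. By Goursat's lemma the image of $\tau_i$ is Zariski dense in $\SO_3\times\SO_3$. This group is connected and semisimple, so the same holds for every open subgroup of $H$. This gives (i).

The same argument applies at every prime to the compatible system formed from $h$ and $g$. That system is therefore irreducible. It is regular and polarized, and totally odd because $9$ is odd. This gives (iii).

We check (ii) with Lemma~\ref{examples}. At a place above $p$ or $\Theta_0$, we have
$$\Ad\rho\sim\Ad\rho_g\qquad\text{and}\qquad\Ad\rho_f\sim\Ad\rho_h.$$
At any other finite place, we have
$$\Ad\rho\sim\Ad\rho_h\qquad\text{and}\qquad\Ad\rho_f\sim\Ad\rho_g.$$
In both cases $\tau_0\sim\tau_1$.

\subsubsection{The contradiction}

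By Theorem~\ref{lifting}, $\tau_0\otimes\eps^{-4}$ becomes automorphic over $KF'$ for some totally real $F'$, and it is still irreducible there. By (C), $\tr\tau_0(c)=\pm1$ for a complex conjugation $c\in G_{F'}$. But $\rho$ is even and $\rho_f$ is odd, so
$$\tr\tau_0(c)=\tr\Ad\rho(c)\cdot\tr\Ad\rho_f(c)=3\cdot(-1)=-3.$$
This contradiction proves Theorem~\ref{main}. \qed

\end{document}
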